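\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{The Grope Filtration Does Not Determine the Slice Genus of Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainresult}{Theorem~\ref{mainresult}}
\newtheorem*{secondaryresult}{Corollary~\ref{secondaryresult}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}

\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

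\begin{abstract}
We ask whether Gropes of every finite height force a link to bound a connected surface of genus zero in the four-ball. For knots this is the main open question about the filtrations of Cochran, Orr and Teichner. We show that the answer is no for every number of components other than one. In particular, there is a two-component link that is Grope concordant at every height to a link bounding an annulus, but that bounds no locally flat annulus itself. The obstruction is a von Neumann signature that sees one step beyond all finite terms of the derived series.
\end{abstract}

\maketitle

\section{Introduction}

Links in this paper are smooth and oriented, and surfaces in $4$-manifolds are locally flat unless we say otherwise. The \emph{slice genus} of a link in $S^3$ is the least genus of a connected oriented surface that it bounds in $D^4$. We call a link \emph{weakly slice} if its slice genus is zero. A knot is thus weakly slice exactly when it is topologically slice, and a two-component link is weakly slice exactly when it bounds an annulus.

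Cochran, Orr and Teichner~\cite{COT03} proposed to approximate slice discs by Gropes. The knots that bound a Grope of height $n$ in $D^4$ form a subgroup $\G_n$ of the concordance group, and these subgroups decrease with $n$. We now know that new obstructions appear at every height. Cochran and Teichner~\cite{CT07} found elements of infinite order in $\G_n/\G_{n.5}$, and Harvey~\cite{Ha08} found infinitely generated quotients for string links. Horn~\cite{Ho10}, building on Cochran, Harvey and Leidy~\cite{CHL09}, proved that $\G_n/\G_{n.5}$ has infinite rank for all $n\geq2$, and that the corresponding quotients for string links contain infinitely generated subgroups.

Behind these results lies the question of whether the approximations converge: if a knot is Grope concordant to a slice knot at every height, must it be slice? The question makes sense for links with any number of components. Our main result answers it for all numbers but one.

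\begin{mainresult}
For every $m\geq2$ there is an $m$-component link $L$ such that
\begin{enumerate}
\item for every $n$, $L$ is height $n$ Grope concordant to a weakly slice link, and
\item $L$ bounds no connected oriented surface of genus zero in any homology $4$-ball.
\end{enumerate}
\end{mainresult}

So an obstruction that is invariant under Grope concordance of some fixed height cannot show that $L$ has positive slice genus. We also obtain a statement about closed surfaces.

\begin{secondaryresult}
There is a compact, simply connected, smooth $4$-manifold with a primitive second homology class that is represented by closed Gropes of every height, but not by a locally flat sphere.
\end{secondaryresult}

The examples come from a planar surface whose group $\pi$ has $\pi^{(\omega)}\neq\pi^{(\omega+1)}$. The reason for this is elementary. The trefoil group acts on $\Z[\frac16]^2$ by scalar multiples of the matrices in $SL_2(\Z)$, and this module has no nonzero quotient on which the action is solvable. We infect the boundary of the surface along curves that lie in $\pi^{(\omega)}$, which changes nothing at any finite height. We then prove that one of these curves survives in a suitable quotient of the group of \emph{any} planar surface, where a signature detects it.

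Several ingredients are borrowed. Playing a large infection against the Cheeger--Gromov bound is due to Cochran and Teichner~\cite{CT07}. Infection along null-homotopic curves was studied by Cochran, Friedl and Teichner~\cite{CFT09}. The closest earlier work on transfinite signatures that we know is that of Cha and Orr~\cite{CO12,CO13}, who used amenable groups to detect elements in the intersection of the lower central series. Our coefficient groups need not be amenable, and we control their $L^2$-Betti numbers with the theorems of Jaikin-Zapirain and L\'opez-\'Alvarez~\cite{JL20,JZ21}. In the opposite direction, Ionin, Ivanov, Kuzminskiy and Mikhailov~\cite{IIKM} recently showed that the lower central series stops at $\omega$ for links with vanishing Milnor invariants.

\begin{rem}
It has been announced that the disc embedding theorem fails for free groups~\cite{O26}. Our theorem is independent of this. The only properties of $4$-manifolds used in the obstruction are Poincar\'e duality and the signature theorem, so Gropes fail to converge here for a reason unrelated to surgery.
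\end{rem}

\begin{rem}
We do not settle the case $m=1$, and we claim nothing about links that bound disjoint discs. Our construction needs one relation more than a slice disc exterior can supply.
\end{rem}

\section{Definitions}\label{definitions}

We write $G^{(n)}$ for the derived series of a group $G$, and we set $G^{(\omega)}=\bigcap_nG^{(n)}$ and $G^{(\omega+1)}=[G^{(\omega)},G^{(\omega)}]$. Modules are left modules. For a link $L$, we write $M_L$ for the result of $0$-surgery on all of its components.

\begin{defn}
A \textbf{grope of height $1$} is a compact, connected, oriented surface with one boundary circle. To obtain a \textbf{grope of height $n+1$}, take such a surface, called the first stage, and attach gropes of height $n$ along a symplectic basis of curves. A grope is \textbf{annular} or \textbf{closed} if its first stage has two boundary circles or none instead. Genus zero is allowed. A \textbf{Grope} is a grope embedded in a $4$-manifold with the untwisted framing~\cite{FQ90,CT07}.

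Two links are \textbf{height $n$ Grope concordant} if their corresponding components cobound disjoint smooth annular Gropes of height $n$ in $S^3\times[0,1]$.
\end{defn}

Every grope has a model in $\mathbb{R}^3$ whose regular neighborhood is a handlebody. Hence, in an oriented $3$-manifold $Y$, every element of $\pi_1(Y)^{(n)}$ is represented by the boundary of an embedded model grope of height $n$. If a link in $Y$ misses this grope, then band summing it with the boundary of the grope is realized by a height $n$ Grope concordance in $Y\times[0,1]$; see~\cite[\S3]{CT07}.

\begin{defn}
Let $\eta=\eta_1\cup\dots\cup\eta_s$ be an unlink in $S^3-L$, and let $J$ be a knot. Replace a tubular neighborhood of each $\eta_i$ by a copy of the exterior $X_J$ of $J$, interchanging meridians and longitudes. The resulting manifold is again $S^3$. The image $L(\eta,J)$ of $L$ is the \textbf{infection} of $L$ by $J$ along $\eta$.
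\end{defn}

Collapsing each $X_J$ to a solid torus gives a degree one map $c\colon M_{L(\eta,J)}\to M_L$. It abelianizes each copy of $\pi_1(X_J)$, and it is a homology equivalence for any coefficient system on $M_L$ in which the $\eta_i$ act trivially.

A group is \textbf{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$. For such a countable group $\Lambda$, let $\D(\Lambda)$ be the division closure of $\Q\Lambda$ in the algebra of operators affiliated to the von Neumann algebra of $\Lambda$. By~\cite{JL20}, $\D(\Lambda)$ is a skew field, and $L^2$-Betti numbers are dimensions over it.

For a closed oriented $3$-manifold $Y$ and a homomorphism $\phi\colon\pi_1(Y)\to\Lambda$, let $\rho(Y,\phi)$ be the von Neumann $\rho$-invariant. Let $\rho_0(J)$ be the average of the Levine--Tristram signature of $J$ over the circle. We use three facts.
\begin{enumerate}
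\item[($\rho1$)] If $\phi$ extends over a compact oriented topological $4$-manifold $W$ with $\del W=Y$, then $\rho(Y,\phi)=\sigma^{(2)}_\Lambda(W)-\sigma(W)$; see~\cite{COT03,Ch16}.
\item[($\rho2$)] There is a constant $C_Y$ such that $|\rho(Y,\phi)|\leq C_Y$ for all $\Lambda$ and $\phi$; see~\cite{CG85,Ch16}.
\item[($\rho3$)] Let $\phi\colon\pi_1(M_L)\to\Lambda$, with $\Lambda$ locally indicable, and suppose that $\phi(\eta_i)\neq1$ for exactly $k$ values of $i$. Then
$$\rho(M_{L(\eta,J)},\phi c_*)-\rho(M_L,\phi)=\pm k\,\rho_0(J).$$
\end{enumerate}
The third fact is usually stated for solvable groups~\cite{COT04,CHL09}, so we recall why it holds. Choose $W_J$ with boundary $M_J$ and with $\pi_1(W_J)\cong\Z$ generated by the meridian. Glue copies of $W_J$ to $M_L\times[0,1]$, identifying the surgery solid torus of $M_J$ with a neighborhood of each $\eta_i$. The result is a cobordism between the two $3$-manifolds. Over $\Q$ and over $\D(\Lambda)$, the first homology of each solid torus injects into that of $W_J$. So the intersection form of the cobordism is the sum of a zero form and the forms of the copies of $W_J$. The $i$-th copy has signature defect $\rho_0(J)$ if $\phi(\eta_i)\neq1$, and zero otherwise.

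Finally, let $X$ be a connected based complex and let $\Q\pi_1(X)\to\R$ be a ring homomorphism. The \textbf{Alexander module} $\A(X;\R)=H_1(X,*;\R)$ depends only on $\pi_1(X)$, and we use the same notation for groups. It is generated by symbols $dg$ with $d(gg')=dg+g\,dg'$, it is presented by Fox derivatives, and $H_1(X;\R)$ is the kernel of the map $dg\mapsto g-1$ to $\R$. There is a natural exact sequence
\begin{equation}\label{uct}
0\to\Ext^1_\R(\A(X;\R),\R)\to H^2(X;\R)\to\Hom_\R(H_2(X;\R),\R).
\end{equation}
To see this, give $X$ a single $0$-cell. A $2$-cocycle that vanishes on cycles is then a homomorphism defined on the $1$-boundaries, and $\A(X;\R)$ is the quotient of the $1$-chains by the $1$-boundaries.

\section{Links Bounding Gropes of Every Height}\label{highgropes}

Fix $m\geq2$. We first build a weakly slice link $L_0$ and find the curves along which to infect it. We then show that these infections can be undone at every finite height.

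\subsection{The seed link $L_0$}\label{seed}

Let $R$ be the square knot, and let $V_0$ be the exterior of its standard ribbon disc. Then $\del V_0=M_R$, the manifold $V_0$ has handles of index at most two, and $\pi_1(V_0)$ is the trefoil group
$$B=\langle a,b\mid a^2=b^3\rangle .$$
The group of $R$ maps onto $B$, and the meridian at the base point maps to $t=b^{-1}a$. Define two elements of $\Z B$ by
$$f=2t-3,\qquad h=16b^2-36b+81 .$$

In a small ball near the base point and disjoint from $R$, draw an unknot $y$, a meridional circle $r$ of $y$, and a split unlink $w_1\cup\dots\cup w_{m-1}$. Give them all the zero framing. Regard $y$ as a dotted circle, so that it adds to $V_0$ a $1$-handle with generator $x$. The normal closure of $x$ in $B*\langle x\rangle$ has abelianization $\Z B$. Orient $r$ so that its class in this module is $-1$. Pushing a finger of $r$ or $w_1$ through $y$, along an arc that represents $g\in B$, changes its class by $\pm g$.

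Push a finger of $r$ through $y$, and then undo this crossing change along an arc that differs from the obvious one by a meridian of $R$. Doing this twice, with suitable signs, makes the class of $r$ equal to $-1+2(t-1)=f$. Push fingers of $w_1$ through $y$ until its class is $h$. The resulting curves have two further properties.
\begin{enumerate}
\item[(i)] If we ignore $R$, then $y\cup r$ is still a Hopf link.
\item[(ii)] If we ignore $y$, then the finger moves are isotopies in $S^3-R$. Hence $r,w_1,\dots,w_{m-1}$ bound disjoint discs in $S^3-R$.
\end{enumerate}
Let $U$ be obtained from $V_0$ by adding the $1$-handle, and $2$-handles along $r$ and the $w_j$. Put $M=\del U$. Then
\begin{equation}\label{piU}
\pi_1(U)=\langle B,x\mid r,\ w_1\rangle ,
\end{equation}
and killing $x$ maps this group onto $B$. Since $U$ has handles of index at most two, $\pi_1(M)\to\pi_1(U)$ is onto.

By (i), the handles $y$ and $r$ cancel in $D^4$. We may therefore regard $R\cup w_1\cup\dots\cup w_{m-1}$ as a link in $S^3$, with $0$-surgery $M$, in which $R$ bounds a disc $D$. The exterior of $D$ has group $\langle B,x\mid r\rangle$. The cancellation leaves all linking numbers and framings of this link equal to zero, because it only slides curves over $r$, which has framing zero and links none of them.

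Thicken each component of this link to an untwisted annulus. Join the annulus of $R$ to each of the others by a short band at the base point. We obtain a planar surface $P\subset S^3$ whose boundary consists of $R$ and $m$ further circles. Let $L_0$ be the link formed by these $m$ circles. It has vanishing linking numbers, and it bounds the planar surface $\Sigma$ obtained by pushing $D\cup P$ into the interior of $D^4$.

\begin{prop}\label{seedgroup}
The group of $\Sigma$ is
$$\pi=\pi_1(D^4-\Sigma)=\langle B,x\mid r,\ tw_1t^{-1}w_1^{-1}\rangle,$$
and $\pi_1(S^3-L_0)\to\pi$ is onto. There is an identification $M_{L_0}=M$ under which the two composites
$$\pi_1(S^3-L_0)\to\pi\to B\qquad\text{and}\qquad\pi_1(S^3-L_0)\to\pi_1(M)\to\pi_1(U)\to B$$
agree.
\end{prop}

\begin{proof}
The surface $\Sigma$ is obtained from $D$ by attaching bands whose cores run around the $w_j$. Each band adds the relation that $w_j$ commutes with $t$, and this relation is trivial for $j>1$. The generators of $\pi$ are represented by loops in $S^3-P$, which gives surjectivity.

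Sliding $R$ over each $w_j$ turns $R\cup w_1\cup\dots\cup w_{m-1}$ into $L_0$. The resulting diffeomorphism of $0$-surgeries is the identity outside a neighborhood of $P$. The group $\pi_1(S^3-P)$ maps onto $\pi_1(S^3-L_0)$, and on it both composites are induced by the inclusion of $S^3-P$ in $D^4-D$.
\end{proof}

\begin{prop}\label{deep}
The kernel $K$ of $\pi\to B$ is contained in $\pi^{(\omega)}$.
\end{prop}

\begin{proof}
By Proposition~\ref{seedgroup},
$$K/[K,K]\cong\Z B/\big(\Z B\,f+\Z B\,(t-1)h\big).$$
If the image of $K$ in $\pi/\pi^{(n)}$ were nontrivial, its abelianization would be a nonzero quotient of this module on which $B^{(n)}$ acts trivially. Lemma~\ref{module} below says that no such quotient exists.
\end{proof}

\subsection{The infection curves}\label{curves}

The group $B$ is finitely presented, so the kernel of $\pi_1(S^3-L_0)\to B$ is normally generated by finitely many elements. Represent them by curves $\eta_1,\dots,\eta_s$ in $S^3-L_0$. After crossing changes among these curves, we may assume that they form an unlink $\eta$. For a knot $J$, our link is
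$$L=L_0(\eta,J).$$

\subsection{Gropes of every height}\label{gropes}

The first lemma is a special case of the argument of Cochran, Friedl and Teichner~\cite{CFT09}. They state their result for slice discs, so we give the proof.

\begin{lem}\label{nullinfection}
Suppose that a link $L'$ bounds a connected planar surface $\Sigma'$ in $D^4$. Let $\eta'$ be an unlink in $S^3-L'$ whose components are null-homotopic in $D^4-\Sigma'$. Then $L'(\eta',J)$ is weakly slice.
\end{lem}

\begin{proof}
Let $N\subset D^4-\Sigma'$ be a regular neighborhood of an immersed disc bounded by $\eta_1'$, with $q\geq1$ double points. Then $N$ is a boundary sum of $q$ copies of $S^1\times D^3$. Its boundary is $0$-surgery on Whitehead doubles of $q$ meridians of the unknot $\eta_1'$; see~\cite[\S6.1]{GS99}. Let $\del_+N$ be the exterior of $\eta_1'$ in $\del N$. Infection along $\eta_1'$ turns $\del N$ into $\del_+N\cup X_J$, which is $0$-surgery on a Whitehead double of $q$ untwisted parallel copies of $J$.

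Parallel copies of $J$ form a boundary link. A Whitehead double of a boundary link bounds disjoint locally flat discs whose exterior has free fundamental group, generated by meridians~\cite{Fr85,FT95}. Let $N_J$ be this exterior.

The collapse $\del N_J\to\del N$ is a homology equivalence. By Stallings' theorem~\cite{St65}, it induces isomorphisms on all lower central quotients. It kills $\pi_1(X_J)$, so this group maps into the intersection of the lower central series of $\pi_1(\del N_J)$, and therefore dies in the free group $\pi_1(N_J)$. In particular the meridian of $\eta_1'$ dies in $N_J$. So the surjection $\pi_1(\del_+N)\to\pi_1(N_J)$ factors through $\pi_1(N)$. Also, the maps from $H_*(\del_+N)$ to $H_*(N)$ and to $H_*(N_J)$ are onto and have the same kernel.

Now replace $N$ by $N_J$ inside $D^4$. By the theorems of van Kampen and Mayer--Vietoris, the result is contractible. Its boundary is $S^3$, so it is homeomorphic to $D^4$~\cite{FQ90}. In this ball $\Sigma'$ is bounded by $L'(\eta_1',J)$, and its new group is a quotient of the old one. The remaining curves of $\eta'$ are therefore still null-homotopic, and we repeat the argument for each of them.
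\end{proof}

\begin{lem}\label{moving}
Let $\Pi=\pi_1(S^3-L_0)$, and let $\gamma_1,\dots,\gamma_s\in\Pi^{(n+1)}$. There is an unlink $\eta'$ in $S^3-L_0$, with $\eta_i'$ representing $\eta_i\gamma_i$, such that $L_0(\eta,J)$ and $L_0(\eta',J)$ are height $n$ Grope concordant.
\end{lem}

\begin{proof}
Every element of $[\Pi,\Pi^{(n)}]$ is a product of commutators $\mu\beta\mu^{-1}\beta^{-1}$, where $\beta\in\Pi^{(n)}$ and $\mu$ is conjugate to a meridian or its inverse. Grope concordances can be stacked, so it suffices to multiply $\eta_1$ by one such commutator.

Change a crossing between $\eta_1$ and $L_0$ to obtain an unlink $\eta''$, with $\eta_1''$ representing $\eta_1\mu$. A crossing change along a short arc $\alpha$ takes $\eta''$ back to $\eta$. Make this crossing change instead along an arc $\alpha'$ that detours around $\beta$. The result is an unlink $\eta'$, with $\eta_1'$ representing $\eta_1\mu\beta\mu^{-1}\beta^{-1}$.

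We can perform these two crossing changes by moving $L_0$ and fixing $\eta''$. This gives links $L_\alpha$ and $L_{\alpha'}$, each a band sum of $L_0$ with a meridian of $\eta_1''$, such that
$$L_0(\eta,J)=L_\alpha(\eta'',J),\qquad L_0(\eta',J)=L_{\alpha'}(\eta'',J).$$
The group of the complement of $L_0\cup\eta''\cup\alpha$ maps onto $\Pi$. So we may choose the detour to follow the boundary of an embedded grope of height $n$ in this complement.

To pass from $L_\alpha$ to $L_{\alpha'}$, band sum one edge of the band with the boundary of the grope. Then remove a collar from the grope and do the same with the other edge. This gives a height $n$ Grope concordance in $(S^3-\eta'')\times[0,1]$, which is not disturbed by infection along $\eta''$.
\end{proof}

\begin{thm}\label{everyheight}
For every knot $J$ and every $n$, the link $L=L_0(\eta,J)$ is height $n$ Grope concordant to a weakly slice link.
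\end{thm}

\begin{proof}
Each $\eta_i$ maps into $K$, hence into $\pi^{(n+1)}$ by Proposition~\ref{deep}. Since $\Pi\to\pi$ is onto, there are $\gamma_i\in\Pi^{(n+1)}$ such that each $\eta_i\gamma_i$ is trivial in $\pi$. Apply Lemma~\ref{moving} and then Lemma~\ref{nullinfection}.
\end{proof}

\section{Algebraic Invariants}\label{invariants}

Fix a knot $J$ with
$$|\rho_0(J)|>C_M+2(m-1).$$
A connected sum of sufficiently many right-handed trefoils will do.

\begin{thm}\label{obstruction}
There is no compact, connected, oriented topological $4$-manifold $W$ such that $\del W=M_L$, $\chi(W)=m-1$, and $H_1(W)$ is infinite cyclic with every meridian of $L$ representing the same generator.
\end{thm}

Before proving this, we deduce the results stated in the introduction.

\begin{thm}\label{mainresult}
For every $n$, the link $L$ is height $n$ Grope concordant to a weakly slice link. It bounds no connected oriented surface of genus zero in any homology $4$-ball.
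\end{thm}

\begin{proof}
The first assertion is Theorem~\ref{everyheight}. Suppose that $L$ bounds a connected planar surface $\Sigma'$ in a homology ball. Its exterior has Euler characteristic $m-1$, and has first homology $\Z$ generated by a meridian. Frame $\Sigma'$ so that its push-off is trivial on first homology. The linking numbers of $L$ vanish, so this induces the zero framing on each component.

Embed $\Sigma'$ in $S^2=\del D^3$, and attach $D^3\times S^1$ to the exterior along $\Sigma'\times S^1$. The result has boundary $M_L$, and it has the same Euler characteristic and first homology as the exterior. This contradicts Theorem~\ref{obstruction}.
\end{proof}

\begin{cor}\label{secondaryresult}
Let $X$ be obtained from $D^4$ by attaching $0$-framed $2$-handles along $L$. The sum of the $m$ standard generators of $H_2(X)$ is represented by locally flat closed Gropes of every height, but not by a locally flat sphere.
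\end{cor}

\begin{proof}
For the Gropes, join the cores of the handles, a Grope concordance, and a planar surface. Now suppose that a sphere represents the class. The intersection form of $X$ vanishes, so the sphere has trivial normal bundle. Its exterior has first homology $\Z$, and each meridian of $L$ represents the same generator, because each cocore meets the sphere algebraically once. Cap the boundary component $S^2\times S^1$ with $D^3\times S^1$. The result has Euler characteristic $m-1$, contrary to Theorem~\ref{obstruction}.
\end{proof}

For the rest of this section we suppose that $W$ is as in Theorem~\ref{obstruction}, and we write $G=\pi_1(W)$. We will show that signatures force the $\eta_i$ to die in a certain group $\widetilde\Gamma$, and that duality forbids this.

\subsection{Coefficient systems}

Let $I$ be the augmentation ideal of $\Q G^{(1)}$. Let $\Gamma$ be the quotient of $G$ by the normal subgroup
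$$\{g\in G^{(1)}: g-1\in I^k\text{ for all }k\}.$$
Then $\Gamma=\Delta\rtimes\Z$, where $\Delta$ is the image of $G^{(1)}$. The groups $1+I/I^k$ are torsion-free and nilpotent, so $\Delta$ is residually torsion-free nilpotent. Put
$$\widetilde\Gamma=\A(W;\Q\Gamma)\rtimes\Gamma ,$$
and map $G$ to $\widetilde\Gamma$ by $g\mapsto(dg,g)$.

We also need the quotient rings $\R_k=\Q G/I^k\Q G$ of $\Q\Gamma$. Each is a skew Laurent polynomial ring over $\Q G^{(1)}/I^k$. Let $\K_k\supset\R_k$ be the corresponding skew Laurent series ring.

\begin{defn}
A homomorphism from $\Q G$ to a local ring $\K$ is \textbf{admissible} if
\begin{enumerate}
\item $g-1$ becomes a unit for each $g\notin G^{(1)}$, and
\item every square matrix over $\Q G$ whose augmentation is invertible over $\Q$ becomes invertible over $\K$.
\end{enumerate}
\end{defn}

The rings $\K_k$ are admissible, since $I$ generates a nilpotent ideal in $\K_k$ with quotient $\Q((t))$. The skew fields $\D(\Gamma)$ and $\D(\widetilde\Gamma)$ are admissible by Lemma~\ref{skewfield} below.

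Let $\K$ be admissible, and consider a finite free complex over $\Q G$ whose rational homology is concentrated in one degree, with dimension $d$. Over the residue skew field of $\K$, its differentials have at least their rational ranks. So its homology over that skew field is again concentrated in one degree, with dimension $d$. Since $\K$ is local, the complex over $\K$ is homotopy equivalent to $\K^d$ in that degree.

\begin{lem}\label{betti}
If $\K$ is admissible, then $H_2(W;\K)$ and $H^2(W;\K)$ are free of rank $m-1$, and $H^3(W,\del W;\K)=0$.
\end{lem}

\begin{proof}
The map $H_1(\del W)\to H_1(W)$ is onto, so $H_3(W;\Q)=0$. Hence the rational homology of $W$ relative to a meridian is concentrated in degree two, with dimension $m-1$. The meridian itself is acyclic over $\K$. Apply the observation above to the chains and cochains of this pair. For the last assertion, use Poincar\'e duality to replace the cochains of $(W,\del W)$ by the chains of $W$.
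\end{proof}

In $M_L$ we let $\eta_i$ denote the meridian of the $i$-th copy of $J$. These curves lie in $G^{(1)}$, and they normally generate the kernel of the composite $\pi_1(M_L)\to\pi_1(M)\to B$.

\begin{lem}\label{die}
Every $\eta_i$ is trivial in $\widetilde\Gamma$.
\end{lem}

\begin{proof}
Let $\Lambda$ be $\Gamma$ or $\widetilde\Gamma$, and suppose that each copy of $\pi_1(X_J)$ has abelian image in $\Lambda$. Then $\pi_1(M_L)\to\Lambda$ factors through $\pi_1(M)$. By $(\rho1)$ and Lemma~\ref{betti}, the $\rho$-invariant of $M_L$ is at most $2(m-1)$ in absolute value. If $k$ of the $\eta_i$ survive in $\Lambda$, then $(\rho2)$ and $(\rho3)$ give
$$k\,|\rho_0(J)|\leq C_M+2(m-1).$$
Hence $k=0$.

The supposition holds for $\Gamma$, because every homomorphism from a knot group to the residually nilpotent group $\Delta$ has abelian image. So each copy of $\pi_1(X_J)$ dies in $\Gamma$. It then maps into the abelian kernel of $\widetilde\Gamma\to\Gamma$, and the supposition holds for $\widetilde\Gamma$ as well.
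\end{proof}

\subsection{Duality}

By Lemma~\ref{die}, $\pi_1(M_L)\to\widetilde\Gamma$ factors through $B$. We obtain a homomorphism $\iota\colon B\to\Gamma$, compatible with the abelianizations, and a module map $\A(B;\Q\Gamma)\to\A(W;\Q\Gamma)$.

Let $(\R,\K)$ be one of the pairs $(\Q\Gamma,\D(\Gamma))$ or $(\R_k,\K_k)$. In each case $\R$ is a ring with involution and is a subring of $\K$. Using $\iota$, we regard $\R$ and $\K$ as coefficient systems on $M$, $M_R$ and $U$. With these coefficients the degree one map $c\colon M_L\to M$ identifies homology, cohomology and Poincar\'e duality, and we suppress it. The map induced by the inclusion of $\del W$ in $W$ then factors as
\begin{equation}\label{factor}
\A(M;\R)\twoheadrightarrow\A(U;\R)\twoheadrightarrow\A(B;\R)\to\A(W;\R).
\end{equation}

\begin{lem}\label{boundary}
The module $H^2(M;\K)$ is free of rank $m-1$. Every class in $H^2(M;\R)$ is the sum of a class that vanishes in $H^2(M;\K)$ and an $\R$-linear combination of the Poincar\'e duals of the meridians of $r,w_1,\dots,w_{m-1}$.
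\end{lem}

\begin{proof}
First, $M_R$ is acyclic over $\K$. Indeed, the exterior of $R$ is rationally acyclic relative to a meridian, while the meridian, the boundary torus and the surgery solid torus are acyclic because $t-1$ is a unit.

Let $C$ be the cobordism from $M_R$ to $M$ obtained by attaching $2$-handles along $y$, $r$ and the $w_j$. These curves are null-homotopic, so $C$ is homotopy equivalent to the wedge of $M_R$ with $m+1$ two-spheres. Thus
$$H^2(C;\R)=H^2(M_R;\R)\oplus\R^{m+1}.$$
The second summand has a basis $e_y,e_r,e_1,\dots,e_{m-1}$ dual to the cocores. These classes restrict on $M$ to the Poincar\'e duals of the corresponding meridians. The pair $(C,M)$ has only $2$-handles, so restriction from $C$ to $M$ is onto in degree two, over $\R$ and over $\K$.

It follows that $H^2(M;\K)$ is generated by the classes $e_y,e_r,e_j$, with relations given by the intersection matrix of the spheres. By property (ii) of Section~\ref{seed} and our choice of fingers, this matrix is
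$$\begin{pmatrix}0&\bar f&\bar h\\ f&0&0\\ h&0&0\end{pmatrix}\oplus 0$$
in the order $y,r,w_1,\dots,w_{m-1}$. The elements $f$ and $\bar f$ have augmentation $-1$, so they are units in $\K$. The relations therefore say that $e_y=0$ and that $e_r$ is a multiple of $e_1$. So $e_1,\dots,e_{m-1}$ is a basis of $H^2(M;\K)$. Both $e_y$ and the summand $H^2(M_R;\R)$ vanish over $\K$, which proves the second assertion.
\end{proof}

\begin{prop}\label{injective}
The composite $\A(U;\R)\to\A(W;\R)$ in \eqref{factor} is injective. Consequently, both of the maps $\A(U;\R)\to\A(B;\R)$ and $\A(B;\R)\to\A(W;\R)$ are injective.
\end{prop}

\begin{proof}
By Lemma~\ref{betti}, the restriction $H^2(W;\K)\to H^2(M;\K)$ is onto. Both modules are free of rank $m-1$ over a local ring, so this map is an isomorphism.

Let $\alpha\in\A(M;\R)$ die in $W$. Then $\alpha\in H_1(M;\R)$, and we must show that $\alpha$ dies in $U$. The meridians of $r$ and the $w_j$ are null-homotopic in $U$, so by \eqref{factor} they die in both $U$ and $W$. By Lemma~\ref{boundary}, we may subtract a combination of them and assume that the Poincar\'e dual $\alpha^*$ vanishes in $H^2(M;\K)$.

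Since $\alpha$ dies in $W$, the class $\alpha^*$ is the restriction of some $\xi\in H^2(W;\R)$. By the first paragraph, $\xi$ vanishes in $H^2(W;\K)$. As $\R\subset\K$, it evaluates to zero on $H_2(W;\R)$. By \eqref{uct}, $\xi$ comes from $\Ext^1_\R(\A(W;\R),\R)$.

Pull this extension class back to $\A(U;\R)$, and apply \eqref{uct} to $U$. We get a class in $H^2(U;\R)$, which restricts to $\alpha^*$ by naturality and \eqref{factor}. By duality in $U$, the class $\alpha$ dies in $U$. The last assertion follows because $\A(U;\R)\to\A(B;\R)$ is onto.
\end{proof}

The next lemma is a variant of Stallings' theorem.

\begin{lem}\label{faithful}
The homomorphism $\iota\colon B\to\Gamma$ is injective.
\end{lem}

\begin{proof}
The trefoil is fibered, so $F=B^{(1)}$ is free on two generators $g_1,g_2$, and
$$B=\langle t,g_1,g_2\mid tg_it^{-1}=\varphi(g_i)\rangle$$
for an automorphism $\varphi$ of $F$. Let $I_F$ be the augmentation ideal of $\Q F$. We claim that an element $\theta\in\Q F$ that vanishes in $\R_k$ lies in $I_F^k$. This is clear for $k=1$. Assume it for $k$, and let $\theta$ vanish in $\R_{k+1}$.

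The linear extension of $d$ sends $I^{k+1}$ to zero in $\A(W;\R_k)$. So $d\theta=\sum_i(\del_i\theta)\,dg_i$ vanishes there, where $\del_i$ denotes the Fox derivative. By Proposition~\ref{injective}, it vanishes in $\A(B;\R_k)$.

The quotient of $\A(B;\R_k)$ by $dt$ is $\R_k^2/\R_k^2(t-\Phi)$, where $\Phi$ is the Fox Jacobian of $\varphi$. The matrix $\Phi$ is invertible over $\Z F$. Hence every nonzero element of $\R_k^2(t-\Phi)$ involves at least two different powers of $t$. The vector $(\del_1\theta,\del_2\theta)$ has degree zero, so it vanishes in $\R_k^2$. By induction $\del_i\theta\in I_F^k$. Therefore $\theta=\sum_i(\del_i\theta)(g_i-1)$ lies in $I_F^{k+1}$, which proves the claim.

Since $\bigcap_kI_F^k=0$, the map $\iota$ is injective on $F$. It is also injective on $B/F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{obstruction}]
Take $\R=\Q\Gamma$. The presentation \eqref{piU} gives
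$$\A(U;\Q\Gamma)=\A(B;\Q\Gamma)\ \oplus\ \Q\Gamma\otimes_{\Q B}\big(\Q B/(\Q B\,f+\Q B\,h)\big),$$
where the second summand is generated by $dx$ and is the kernel of the map to $\A(B;\Q\Gamma)$. By Lemma~\ref{faithful}, $\Q\Gamma$ is a free $\Q B$-module. By Lemma~\ref{module} below, the second summand is therefore nonzero. This contradicts Proposition~\ref{injective}.
\end{proof}

\section{Calculations in Group Rings}\label{calculations}

It remains to prove two algebraic lemmas. The first explains our choice of $f$ and $h$.

\begin{lem}\label{module}
The module $\Q B/(\Q B\,f+\Q B\,h)$ is nonzero. The module $\Z B/(\Z B\,f+\Z B\,(t-1)h)$ has no nonzero quotient on which $B$ acts through a solvable group.
\end{lem}

\begin{proof}
Put $\nu=3/2$, so that $f=2(t-\nu)$ and $h=16(b^2-\nu^2b+\nu^4)$. Let $z=a^2=b^3$, which is central in $B$, and recall that $a=bt$. If $\Bbbk$ is a prime field of characteristic other than $2$ and $3$, let $B$ act on $S_\Bbbk=\Bbbk^2$ by
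$$t\mapsto\nu\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b\mapsto\nu^2\begin{pmatrix}0&1\\-1&1\end{pmatrix}.$$
Both $a^2$ and $b^3$ act as $-\nu^6$, so this is a representation. It is simple. Modulo scalars its image is $PSL_2(\Z)$, or $PSL_2(\mathbb{F}_\ell)$ with $\ell\geq5$, so it is not solvable. The first basis vector is killed by $f$ and $h$. Taking $\Bbbk=\Q$ proves the first assertion.

The second module is cyclic, so it suffices to show that the action on each simple quotient $S$ is not solvable. Let $v\in S$ be the image of $1$. Since $2tv=3v$, neither $2$ nor $3$ annihilates $S$, and the action on $S$ is not trivial. Let $\Bbbk$ be the subfield of $\operatorname{End}_B(S)$ generated by $z$. Put $u=(b^2-\nu^2b+\nu^4)v$. The relations $tv=\nu v$ and $tu=u$ become
$$av=\nu bv,\qquad au=bu,$$
and the definition of $u$ gives
\begin{equation}\label{cube}
(b+\nu^2)u=(z+\nu^6)v .
\end{equation}
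Apply $a-\nu b$ to \eqref{cube}. The right side dies, and $abu=a^2u=zu$. We obtain
\begin{equation}\label{square}
b^2u=\nu^{-1}zu+\tau\,bu,\qquad\text{where }\tau=\nu-\nu^2 .
\end{equation}

Suppose that $u\neq0$. The $\Bbbk$-span of $u$ and $bu$ is invariant under $a$ and $b$, so it equals $S$. If it is a line, then $a$ and $b$ act by the same scalar. This scalar is $1$ because $a^2=b^3$, so the action is trivial, which is impossible. If it is a plane, apply $b$ to \eqref{square} and compare the coefficients of $u$. We get $z=\tau\nu^{-1}z$. Hence $\tau=\nu$ and $\nu^2=0$, which is also impossible.

So $u=0$. Then $z=-\nu^6$ by \eqref{cube}, and $\Bbbk$ is a prime field. Consider the $\Bbbk B$-module with one generator $v$ and the relations $av=\nu bv$, $hv=0$ and $zv=-\nu^6v$. It is spanned by $v$ and $bv$, and it maps onto both $S$ and $S_\Bbbk$. Hence $S\cong S_\Bbbk$, and the action on $S$ is not solvable.
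\end{proof}

For the second lemma, let $\E*\Delta$ be a crossed product of a field $\E$ with a locally indicable group $\Delta$. A skew field containing $\E*\Delta$ and generated by it is \textbf{Hughes-free} if the following holds. Whenever $\Delta_1\lhd\Delta_2\leq\Delta$, with $\Delta_2$ finitely generated and $\Delta_2/\Delta_1$ infinite cyclic generated by $g$, the powers of $g$ are linearly independent over the skew subfield generated by $\E*\Delta_1$. We use three known results.
\begin{enumerate}
\item[(a)] A Hughes-free skew field is unique up to isomorphism over $\E*\Delta$~\cite{Hu70}.
\item[(b)] If $\Delta$ is residually torsion-free nilpotent, then the Hughes-free skew field exists and is \emph{universal}. This means that a square matrix over $\E*\Delta$ is invertible over it as soon as the matrix becomes invertible under some homomorphism to a skew field~\cite{JZ21}.
\item[(c)] For locally indicable groups $H\leq\Lambda$, elements of distinct cosets of $H$ are linearly independent over $\D(H)\subset\D(\Lambda)$. This standard property of affiliated operators is used in~\cite{JL20} to show that $\D(\Lambda)$ is Hughes-free.
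\end{enumerate}

\begin{lem}\label{skewfield}
Let $\Gamma=\Delta\rtimes\Z$, where $\Delta$ is countable and residually torsion-free nilpotent. Let $\N$ be a countable $\Q\Gamma$-module, possibly zero, and put $\Lambda=\N\rtimes\Gamma$. Then $\Lambda$ is locally indicable, and every square matrix over $\Q\Lambda$ with invertible augmentation is invertible over $\D(\Lambda)$.
\end{lem}

\begin{proof}
Extensions of locally indicable groups are locally indicable, which gives the first assertion. We first prove the second assertion for the subgroup $H=\N\rtimes\Delta$. Let $A$ be a square matrix over $\Q H$ with invertible augmentation.

Let $\E$ be the fraction field of the group algebra of $\N$. By (c), $\D(H)$ is the Hughes-free skew field of the skew group ring $\E*\Delta$. By (b), it suffices to find one homomorphism from $\E*\Delta$ to a skew field that makes $A$ invertible.

Let $\E_0$ be the fraction field of the symmetric algebra of the $\Q$-vector space $\N$, and let $s$ be a central variable. Send each $n\in\N$ to $\exp(sn)\in\E_0[[s]]$. Distinct exponentials are linearly independent, by Vandermonde's determinant. So this defines a $\Delta$-equivariant embedding $\E\to\E_0((s))$. If $\mathcal{S}$ is the Hughes-free skew field of $\E_0*\Delta$, we obtain a homomorphism
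$$\E*\Delta\to\mathcal{S}((s)).$$
It takes $A$ to a power series whose constant term is the image $A_0$ of $A$ over $\Q\Delta$. The skew subfield of $\mathcal{S}$ generated by $\Q\Delta$ is Hughes-free, so it is universal by (a) and (b). Since the augmentation of $A_0$ is invertible, $A_0$ is invertible over $\mathcal{S}$. Hence $A$ is invertible over $\mathcal{S}((s))$, as required.

We pass from $H$ to $\Lambda=H\rtimes\langle t\rangle$ by the argument of Strebel~\cite{St74}. By (c), $\D(\Lambda)$ is the Ore skew field of fractions of $\D(H)[t^{\pm1}]$. Let $A$ be a square matrix over $\Q\Lambda$ with invertible augmentation, and suppose that it is singular over $\D(\Lambda)$. Then $vA=0$ for some nonzero row $v=\sum_{j=0}^dv_jt^j$, with the $v_j$ rows over $\D(H)$.

Write $t^jA=\sum_lA_{jl}t^l$, with the $A_{jl}$ matrices over $\Q H$. The block matrix $(A_{jl})$, for $0\leq j\leq d$, then has linearly dependent rows over $\D(H)$. Its augmentation represents multiplication by the image of $A$ over $\Q[t^{\pm1}]$, acting on rows of polynomials of degree at most $d$. This multiplication is injective, since the determinant is nonzero at $t=1$. So some maximal square submatrix of $(A_{jl})$ has invertible augmentation. By the first part of the proof it is invertible over $\D(H)$, a contradiction.
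\end{proof}

\begin{thebibliography}{IIKM26}

\bibitem[Ch16]{Ch16} J.~C. Cha, \emph{A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. \textbf{69} (2016).

\bibitem[CO12]{CO12} J.~C. Cha and K.~E. Orr, \emph{$L^2$-signatures, homology localization, and amenable groups}, Comm. Pure Appl. Math. \textbf{65} (2012).

\bibitem[CO13]{CO13} J.~C. Cha and K.~E. Orr, \emph{Hidden torsion, 3-manifolds, and homology cobordism}, J. Topol. \textbf{6} (2013).

\bibitem[CG85]{CG85} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. \textbf{21} (1985).

\bibitem[CFT09]{CFT09} T.~Cochran, S.~Friedl and P.~Teichner, \emph{New constructions of slice links}, Comment. Math. Helv. \textbf{84} (2009).

\bibitem[CHL09]{CHL09} T.~Cochran, S.~Harvey and C.~Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. \textbf{13} (2009).

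\bibitem[COT03]{COT03} T.~Cochran, K.~Orr and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. \textbf{157} (2003).

\bibitem[COT04]{COT04} T.~Cochran, K.~Orr and P.~Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. \textbf{79} (2004).

\bibitem[CT07]{CT07} T.~Cochran and P.~Teichner, \emph{Knot concordance and von Neumann $\rho$-invariants}, Duke Math. J. \textbf{137} (2007).

\bibitem[Fr85]{Fr85} M.~Freedman, \emph{A new technique for the link slice problem}, Invent. Math. \textbf{80} (1985).

\bibitem[FQ90]{FQ90} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[FT95]{FT95} M.~Freedman and P.~Teichner, \emph{4-manifold topology II: Dwyer's filtration and surgery kernels}, Invent. Math. \textbf{122} (1995).

\bibitem[GS99]{GS99} R.~Gompf and A.~Stipsicz, \emph{4-manifolds and Kirby calculus}, American Mathematical Society, 1999.

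\bibitem[Ha08]{Ha08} S.~Harvey, \emph{Homology cobordism invariants and the Cochran--Orr--Teichner filtration of the link concordance group}, Geom. Topol. \textbf{12} (2008).

\bibitem[Ho10]{Ho10} P.~D. Horn, \emph{The non-triviality of the Grope filtrations of the knot and link concordance groups}, Comment. Math. Helv. \textbf{85} (2010); arXiv:0804.2661.

\bibitem[Hu70]{Hu70} I.~Hughes, \emph{Division rings of fractions for group rings}, Comm. Pure Appl. Math. \textbf{23} (1970).

\bibitem[IIKM26]{IIKM} V.~Ionin, S.~O. Ivanov, A.~Kuzminskiy and R.~Mikhailov, \emph{Pronilpotent completions of groups and concordance theory}, arXiv:2612.34007.

\bibitem[JZ21]{JZ21} A.~Jaikin-Zapirain, \emph{The universality of Hughes-free division rings}, Selecta Math. \textbf{27} (2021).

\bibitem[JL20]{JL20} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020).

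\bibitem[O26]{O26} OpenAI, \emph{A boundary-only obstruction to four-dimensional disk embedding}, preprint, September 2026.

\bibitem[St65]{St65} J.~Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965).

\bibitem[St74]{St74} R.~Strebel, \emph{Homological methods applied to the derived series of groups}, Comment. Math. Helv. \textbf{49} (1974).

\end{thebibliography}

\end{document}
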